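\documentclass[11pt]{article}
\usepackage{a4wide}
\usepackage{amsthm, amssymb}
\usepackage{amsmath}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}

\begin{document}
\title{Fully Dynamic Separators for Minor-Free Graphs in Polylogarithmic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An $n$-vertex graph excluding a fixed minor has a separator of size $O(\sqrt n)$, and one can be found in linear time. When edges are inserted and deleted, periodic recomputation maintains such a separator in $O(\sqrt n)$ time per update. We give two deterministic algorithms that are much faster. The first maintains a separator of size $\sqrt n\,\mathrm{polylog}\,n$ in polylogarithmic amortized update time. For any $p$, it can also list $\sqrt{np}\,\mathrm{polylog}\,n$ vertices whose removal leaves components with at most a $1/p$-fraction of the vertex weight, in time obeying the same bound. The second maintains a separator of the optimal size $O(\sqrt n)$ in $O(n^\epsilon)$ amortized update time, for any constant $\epsilon>0$. Neither needs an embedding or a degree bound, and to our knowledge both results are new already for planar graphs. The main tool is a hierarchy of $O(\log n)$ explicitly maintained minors in which the separator size suffers only $O(\log\log n)$ constant-factor losses.
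\end{abstract}

\section{Introduction}
A separator of a vertex-weighted graph is a set of vertices whose removal leaves no component with more than a fixed fraction of the total weight. Many algorithms for planar and minor-free graphs begin by computing a small separator, so the time needed for this has been studied closely.

Lipton and Tarjan~\cite{LT} found separators of size $O(\sqrt n)$ in planar graphs in linear time. Alon, Seymour, and Thomas~\cite{AST} obtained this size for $K_h$-minor-free graphs in $O(n^{3/2})$ time for fixed $h$, and Plotkin, Rao, and Smith~\cite{PRS} treated excluded shallow minors. Reed and Wood~\cite{RW} achieved linear time with size $O(n^{2/3})$. Wulff-Nilsen~\cite{WN11,WN14} obtained speed-ups from compact representations of the graph and from dynamic distance oracles. For fixed $h$, the static problem was settled by Bonnet, Korhonen, Le, Li, and Masa\v{r}\'ik~\cite{BKLLM}, who find a separator of size $O(\sqrt n)$ in linear time. Later work has improved the dependency on $h$~\cite{LS,Lin,CLS}.

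We consider the dynamic problem, where the graph undergoes edge insertions and deletions and remains $K_h$-minor-free. The standard approach is to add an endpoint of each new edge to the separator and to recompute it after $\sqrt n$ updates. This takes $O(\sqrt n)$ time per update, and no static algorithm can improve it further. The expander hierarchy of Goranci, R\"acke, Saranurak, and Tan~\cite{GRST} maintains a tree decomposition of width $n^{1/2+o(1)}$ in $n^{o(1)}$ update time, but only if the degree is bounded. Like the more recent structure of~\cite{GHKMZ}, it approximates edge cuts, and a planar graph need not have any small balanced edge cut. Korhonen~\cite{Kor} handles graphs of treewidth $k$ in $2^{O(k)}\log n$ update time, which does not help when $k$ is near $\sqrt n$. Armon and Reif~\cite{AR} obtain polylogarithmic update time for sphere separators, using the coordinates of a given point set.

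Our first result (Theorem~\ref{Thm:Main}) is a deterministic data structure with polylogarithmic amortized update time that maintains a separator of size $\sqrt n\,\mathrm{polylog}\,n$. Given any $p$, it also cuts the current graph into components with at most a $1/p$-fraction of the weight. It uses $\sqrt{np}\,\mathrm{polylog}\,n$ vertices and as much time, and each component has $\sqrt{n/p}\,\mathrm{polylog}\,n$ neighbors. The exponents of the logarithms depend on $h$. Our second result (Theorem~\ref{Thm:Opt}) removes the logarithmic factors from the size, at the price of $O(n^\epsilon)$ update time. We do not obtain size $O(\sqrt n)$ and polylogarithmic time simultaneously.

The idea is as follows. Suppose that the graph has been contracted to a minor with $N$ vertices, each of which can be cut off by removing $\theta$ original vertices. Then a separator of size $O(\theta\sqrt N)$ can be computed from the minor, so we want $N\theta^2$ to stay close to $n$. We can afford to process the minor once every $N$ updates, which suggests a chain of minors in which $N$ is halved at each step. But if every step loses a constant factor in $N\theta^2$, the total loss is polynomial. We therefore contract far more than the time bound requires and go from $\theta$ to about $\theta^2$ in one step. The next $N$ updates may shatter the result into $N$ fragments again, but they increase the total cost of cutting by only $O(N)$. We show that the fragments can be kept glued together, through logarithmically many levels, with one constant-factor loss in total. Since $\theta$ can be squared only $O(\log\log n)$ times, the overall loss is polylogarithmic.

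Several ingredients are standard. Contracting connected sets and merging those with equal neighborhoods is how Reed and Wood~\cite{RW} shrink a static minor-free graph. We also use Frederickson's $r$-divisions~\cite{Fre}, rebuilding at geometrically spaced intervals as in Bentley and Saxe~\cite{BS}, and the rule of relabeling the smaller side of a split.

Section~\ref{sec:Prelim} collects the static tools. Section~\ref{sec:Generic} reduces the problem to two transformations of dynamic graphs, which are implemented in Sections~\ref{sec:Divide} and~\ref{sec:Coarsen}. Section~\ref{sec:Opt} gives the second algorithm, and Section~\ref{sec:Concl} lists open problems.

\section{Preliminaries}\label{sec:Prelim}
All graphs are simple and undirected. We fix $h\geq 3$ and write \emph{minor-free} for $K_h$-minor-free. Constants may depend on $h$, and $\tilde O$ hides a fixed power of $\log n$. The input is a graph $G$ on a fixed set $V$ of $n$ vertices with fixed non-negative weights, normalized so that $w(V)=1$. Arithmetic on weights takes constant time. An \emph{update} inserts or deletes an edge, and $G$ is minor-free at all times. For $p\geq 2$, a \emph{$p$-separator} is a set $X\subseteq V$ such that every component of $G-X$ has weight at most $1/p$. A \emph{separator} is a $2$-separator.

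The following lemma is well known.
\begin{lemma}\label{Lem:Sparse}
A minor-free graph on $m$ vertices has $O(m)$ edges. If its vertices are partitioned into a set $A$ and an independent set $I$, then the vertices of $I$ have $O(|A|+1)$ distinct neighborhoods, and only $O(|A|)$ of them have degree at least $h$.
\end{lemma}
\begin{proof}
The first claim is due to Mader~\cite{Mad}. While some vertex of $I$ has two non-adjacent neighbors, contract it into one of them. This adds an edge inside $A$, so it happens $O(|A|)$ times. The neighborhood of each remaining vertex of $I$ is unchanged and is now a clique, so it has fewer than $h$ vertices. The graph on $A$ has bounded degeneracy and hence $O(|A|+1)$ cliques.
\end{proof}

An \emph{$r$-division} of an $m$-vertex graph, for $2\leq r\leq m$, is a partition of its edges into $O(m/r)$ regions, each with at most $r$ vertices, of which $O(\sqrt r)$ are shared with other regions. A minor-free graph has a balanced separator of size $O(\sqrt m)$ that can be found deterministically in $O(m)$ time~\cite{BKLLM}. With this subroutine, Frederickson's recursive procedure~\cite{Fre} finds an $r$-division in $O(m\log m)$ time. We use it in the following form.
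\begin{lemma}\label{Lem:Division}
Let $H$ be a minor-free graph with vertex loads $\lambda(v)\geq 1$ summing to $m=n^{O(1)}$, and let $r\geq 2$. In $\tilde O(m)$ time we can find a set $S$ of $O(m/\sqrt r)$ vertices such that each component of $H-S$ has load at most $r$ and has $O(\sqrt r)$ neighbors in $S$.
\end{lemma}
\begin{proof}
If $m\leq r$, take $S=\emptyset$. Otherwise attach $\lceil\lambda(v)\rceil$ leaves to each vertex $v$, which keeps the graph minor-free, and let $S$ be the set of shared vertices of an $r$-division. No new leaf is in $S$. A component of $H-S$ lies in one region together with its leaves and its neighbors.
\end{proof}

Finally, we use the deterministic connectivity structure of Holm, de Lichtenberg, and Thorup~\cite{HDT}. It supports edge updates in $O(\log^2n)$ amortized time. It can identify the component of a vertex, report sums of vertex values over it, and list it, in $O(\log n)$ time per item reported.

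\section{A Generic Algorithm}\label{sec:Generic}

\subsection{Sketches}
A \emph{sketch} $\Gamma$ of $G$ is a partition of $V$ into \emph{parts}, viewed as a graph in which two parts are adjacent if $G$ has an edge between them. We require this graph to be minor-free. Parts need not be connected in $G$. Each edge $e$ of $\Gamma$ has a positive integer \emph{cost} $c(e)$ and a \emph{cover}. The cover is a set of at most $c(e)$ vertices from the two parts that meets every edge of $G$ between them. We write $c(P)$ for the total cost of the edges incident to a part $P$. A part is \emph{trivial} if it is a single vertex of $G$. The \emph{grain} of $\Gamma$ is the largest weight of a component of some $G[P]$ with more than one vertex, or $0$ if there is none.

The graph $G$ itself is a sketch with unit costs. Every other sketch will be a quotient of an earlier one. Unless we say otherwise, an edge of a quotient gets the sum of the costs and the union of the covers of the edges it represents. We store the graph of a sketch, its costs, the values $w(P)$ and $|P|$, and pointers to and from the earlier sketch. Parts and covers are not stored explicitly. There will be $O(\log n)$ sketches in all, so by following pointers we can find the part containing a given vertex in $\tilde O(1)$ time and list the cover of $e$ in $\tilde O(c(e))$ time.

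The change of a sketch caused by one update of $G$ is a \emph{step}. An \emph{epoch} is a sequence of steps in which the partition is only refined. When a new epoch begins, the sketch is replaced as a whole and everything derived from it is built anew. The update causing this belongs to neither epoch.

Consider a step within an epoch. An edge of the new sketch \emph{descends} from an old edge $PQ$ if its ends are contained in $P$ and $Q$. If it descends from no old edge, it is \emph{fresh}. Every old edge has a descendant, except possibly the one containing a deleted edge of $G$. The \emph{growth} of the step is
\[
1+(\mbox{increase in the number of parts})+\sum_{e\ \mathrm{fresh}}c(e)+\sum_{e\ \mathrm{old}}\bigl(c'(e)-c(e)\bigr)_+ ,
\]
where $c'(e)$ is the total cost of the descendants of $e$ and $x_+=\max\{x,0\}$. The growth of an epoch is the sum over its steps.

A step is communicated by its \emph{transcript}. This is the list of vertex and edge records that are created, removed, or altered, where each new vertex record names the old part it comes from. A transcript can be much longer than the growth, since splitting one part may reattach many edges. The distinction matters: we can afford logarithmic factors in running times, but not in the growth.

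We alternate between two kinds of epochs.
\begin{itemize}
\item An epoch is \emph{$(N,\theta)$-compact} if there are always at most $N$ parts, the growth is at most $N$, every non-trivial part has $c(P)\leq\theta$, and every edge incident to a trivial part has cost $1$.
\item An epoch is \emph{$(N,b)$-cheap} if the initial number of parts, the initial total cost, and the growth sum to at most $N$, and every non-trivial part has $c(P)\leq b$.
\end{itemize}

\subsection{Extracting a separator}
\begin{lemma}\label{Lem:Extract}
Let $\Gamma$ be a sketch in an $(N,\theta)$-compact epoch, with grain at most $1/p$ and $N\geq 2p$. A $p$-separator $X$ of size $O(\theta\sqrt{Np})$ can be found in $\tilde O(N+\theta\sqrt{Np})$ time. Each component of $G-X$ has $O(\theta\sqrt{N/p})$ neighbors.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{Lem:Division} to $\Gamma$ with $\lambda(P)=1+Nw(P)$ and $r=N/p$, obtaining a set $S$ of $O(\sqrt{Np})$ parts. Let $X$ consist of the trivial parts in $S$, the covers of all edges incident to non-trivial parts in $S$, and the fewer than $p$ vertices of weight above $1/p$. The latter are read from a presorted list. The size and time bounds follow.

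No edge of $G-X$ leaves a part in $S$. Hence a component $A$ of $G-X$ lies within a component of $\Gamma-S$ or within a non-trivial part $P\in S$. In the first case $w(A)\leq r/N=1/p$. Each neighbor of $A$ is then one of the $O(\sqrt r)$ adjacent parts in $S$ or belongs to the cover of an edge incident to a non-trivial one, so there are $O(\theta\sqrt r)$ neighbors. In the second case $w(A)\leq 1/p$ by the bound on the grain and the choice of $X$. Vertices of weight above $1/p$ are isolated in $G[P]$, so each neighbor of $A$ is in the cover of an edge incident to $P$, and there are at most $\theta$ of them.
\end{proof}

\subsection{Stages}
The next two lemmas are proved in Sections~\ref{sec:Divide} and~\ref{sec:Coarsen}. In both, $C\geq 2$ is a sufficiently large constant and the input is one epoch of a sketch with grain at most $\mu$ and total transcript length $L$. The output is produced online in $\tilde O(N+L)$ total time, and its total transcript length is $O(L)+\tilde O(N)$.

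\begin{lemma}[\texttt{divide}]\label{Lem:Divide}
An $(N,\theta)$-compact epoch with $2\leq\theta^2\leq N$ can be transformed into a $(CN,C\theta^2)$-cheap epoch of a sketch with grain at most $\max\{\mu,C\theta^2/N\}$.
\end{lemma}

\begin{lemma}[\texttt{coarsen}]\label{Lem:Coarsen}
An $(N,b)$-cheap epoch with $2\leq b\leq N$ can be transformed into at most $Cb$ consecutive $(CN/b,Cb)$-compact epochs of a sketch with grain at most $\max\{\mu,2b/N\}$.
\end{lemma}

The generic algorithm is given a sketch $\Gamma_0$ whose epochs are $(N_0,\theta_0)$-compact, with $\theta_0\geq C$ and grain at most $C^2/N_0$. It maintains the sketches
\[
\Gamma_{i+1}=\texttt{coarsen}(\texttt{divide}(\Gamma_i)),\qquad N_{i+1}=CN_i/\theta_i^2,\qquad\theta_{i+1}=C^2\theta_i^2,
\]
up to the first index $s$ with $N_s\leq C\theta_s^2$. We call the passage from $\Gamma_i$ to $\Gamma_{i+1}$ a \emph{stage}.

By the two lemmas, the epochs of $\Gamma_i$ are $(N_i,\theta_i)$-compact. The $N_i$ decrease and $C\theta_i^2/N_i=C^2/N_{i+1}$, so the grain of $\Gamma_i$ is at most $C^2/N_i$. If $E_i$ is the number of epochs of $\Gamma_i$, then $E_{i+1}\leq C^2\theta_i^2E_i$. Therefore
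\begin{equation}\label{Eq:Stages}
N_i\theta_i^2=C^{5i}N_0\theta_0^2,\qquad E_iN_i\leq C^{3i}E_0N_0,\qquad\theta_i\geq\theta_0^{2^i}.
\end{equation}
The total transcript lengths satisfy $L_{i+1}=O(L_i)+\tilde O(E_iN_i)$. Hence the total time for all stages is
\begin{equation}\label{Eq:Time}
2^{O(s)}\cdot\tilde O(E_0N_0+L_0).
\end{equation}

\paragraph{Queries:}
Let $p\leq N_0/C^2$ be given, and let $i$ be the first index with $N_i\leq C\theta_i^2p$. Then $N_i\geq C^2p$, by assumption if $i=0$ and by the minimality of $i$ otherwise. So Lemma~\ref{Lem:Extract} applies to $\Gamma_i$. Since $N_i\leq\theta_i\sqrt{CN_ip}$, it follows from~(\ref{Eq:Stages}) that we get a $p$-separator of size
\begin{equation}\label{Eq:Size}
2^{O(s)}\cdot O(\theta_0\sqrt{N_0p})
\end{equation}
in time exceeding this bound by a factor $\tilde O(1)$. The bound on the number of neighbors of each component is smaller than~(\ref{Eq:Size}) by a factor $p$.

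\subsection{Maintaining a quotient}
Both transformations group the vertices of a sketch into connected \emph{blocks}. In each step, the pieces of a split vertex stay in its block, and each block is then replaced by the components of the subgraph it induces. A block may also be broken up further by naming the edges between the new blocks.

\begin{lemma}\label{Lem:Blocks}
Over at most $M$ steps of an epoch with at most $M$ parts and transcript length $L$, the blocks and the quotient by them can be maintained in $\tilde O(M+L)$ time. In total, $O(M\log n)$ vertices and edge ends are moved to a block with a new name.
\end{lemma}
\begin{proof}
Keep the edges inside blocks in a connectivity structure. Let the size $z$ of a block be its number of vertices plus its number of edge ends. By Lemma~\ref{Lem:Sparse}, the sizes always sum to $O(M)$. At most one edge per step has no descendant, so all increases in size also sum to $O(M)$. An edge between blocks has no descendants inside a block, so $O(M)$ edges are named in total.

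When a block breaks, its pieces are found from the vertices and edges in the transcript and from the named edges. A largest piece keeps the name of the block. The other pieces are listed, and the quotient is corrected for each of their vertices and edge ends. This decreases $\sum z\log_2z$, taken over all blocks, by at least the total size of the listed pieces. The initial value and the total increase of this sum are $O(M\log n)$.
\end{proof}

\section{Dividing a Compact Sketch}\label{sec:Divide}
In this section we prove Lemma~\ref{Lem:Divide}. Let $\Gamma$ be the input and put $r=\theta^2$. We group the vertices of $\Gamma$ into connected blocks and output the quotient $\Lambda$. It is a minor of $\Gamma$ and hence a sketch. The \emph{load} of a vertex $P$ of $\Gamma$ is
\[
\lambda(P)=1+\deg_\Gamma(P)+Nw(P)+\mathrm{ext}(P),
\]
where $\mathrm{ext}(P)$ is the total cost of the edges from $P$ to other blocks. The load of a block is the sum over its vertices. A block is \emph{composite} if it contains more than one vertex of $\Gamma$.

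\paragraph{Cutting a block:}
To \emph{cut} a block $A$, apply Lemma~\ref{Lem:Division} to $\Gamma[A]$ with these loads and with parameter $r$. Each vertex of the resulting set $S$ becomes a block, and so does each component of $\Gamma[A]-S$. This takes $\tilde O(\lambda(A))$ time.

The edges that now join different blocks for the first time are incident to $S$. Those incident to non-trivial parts in $S$ cost at most $\theta|S|=O(\lambda(A))$ in total. The others cost $1$ each, and there are at most $\lambda(A)$ of them. So the cut exposes cost $O(\lambda(A))$.

A component of $\Gamma[A]-S$ had load at most $r$ before the cut. It has $O(\theta)$ neighbors in $S$, so its edges to the non-trivial ones cost $O(\theta^2)$, and it has at most $r$ edges to the trivial ones. Thus its new load is at most $Kr$, for a constant $K\geq 1$. Loads outside $A$ do not change.

\paragraph{The algorithm:}
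Start with the components of $\Gamma$ as blocks. In a step, composite blocks are replaced by their components. If the only vertex of a non-composite block is split, each piece becomes its own block. Initially and after each step, we cut every composite block of load above $2Kr$.

\paragraph{Analysis:}
Let $\Phi$ be the sum of $(\lambda(A)-Kr)_+$ over composite blocks $A$. Before the first cuts, $\mathrm{ext}$ is zero and $\Phi=O(N)$. Replacing a block by its components leaves $\mathrm{ext}$ unchanged and does not increase $\Phi$. Apart from cuts, the load of a composite block increases only when the number of its vertices, the sum of their degrees, or the cost of the edges leaving it increases. Over the epoch these increases sum to $O(N)$, by Lemma~\ref{Lem:Sparse} and the bound on the growth. Cutting $A$ decreases $\Phi$ by at least $\lambda(A)/2$. Hence the loads of all blocks ever cut sum to $O(N)$, and so does the cost exposed by cuts.

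The sketch $\Lambda$ has at most $N$ parts. Its initial cost was exposed by cuts, and each cost term in its growth is accounted for by a cut or by the growth of $\Gamma$. A composite block has $c(A)\leq\lambda(A)\leq 2Kr$ and $w(A)\leq 2Kr/N$. Any other block is a part of $\Gamma$. So for large enough $C$, the epoch is $(CN,C\theta^2)$-cheap and the grain is as claimed. The bounds on time and transcript length follow from Lemma~\ref{Lem:Blocks}. This proves Lemma~\ref{Lem:Divide}.

\section{Coarsening a Cheap Sketch}\label{sec:Coarsen}
We now prove Lemma~\ref{Lem:Coarsen}. Let $\Lambda$ be the input. In this section we call its vertices \emph{atoms} and give an atom $P$ the \emph{mass}
\[
\omega(P)=1+c(P)+Nw(P).
\]
The total mass is always at most $4N$. An atom is \emph{touched} in a step if it is split, if it contains an endpoint of the update, or if its mass increases. A step of growth $g$ touches $O(g)$ atoms, and the increases in mass, counting the pieces of an atom together, sum to $O(g)$.

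\subsection{Clusters and bundles}
Let $J=\lceil\log_2b\rceil$. For each level $j=0,\ldots,J$, we keep a partition of the atoms into \emph{clusters} that are connected in $\Lambda$. Each cluster is either \emph{loose} or \emph{packed}. At level $0$, the clusters are the single atoms and all are loose. The packed clusters of a level are grouped into \emph{bundles}. Those with the same set of neighboring clusters form one bundle if this set has size less than $h$, and every other packed cluster is a bundle by itself. We maintain three invariants.
\begin{enumerate}
\item No two packed clusters of the same level are adjacent.
\item Each cluster of level $j-1$ lies in a cluster of level $j$. For each bundle of level $j-1$, either all its members lie in one cluster of level $j$, or each of them is a packed cluster of level $j$.
\item A cluster with more than one atom has mass at most $2b$.
\end{enumerate}
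Let $\Lambda_j$ be the quotient of $\Lambda$ whose vertices are the loose clusters and the bundles of level $j$. By invariant~1, it is obtained from $\Lambda$ by deleting all but one member of each bundle and contracting the remaining clusters. So it is a sketch. By Lemma~\ref{Lem:Sparse}, if level $j$ has $a$ loose clusters then $\Lambda_j$ has $O(a+1)$ vertices and edges. By invariant~2, $\Lambda_j$ is a quotient of $\Lambda_{j-1}$. Note that the bound in invariant~3 is the same at all levels. This is why no loss accumulates.

\subsection{Building a level}
To build level $j$ from $\Lambda_{j-1}$, start with each vertex of $\Lambda_{j-1}$ as a block. Call a block \emph{light} if its mass is at most $b/2$ and \emph{heavy} otherwise. While two light blocks are adjacent, merge them.

A \emph{bundle block} is a block consisting of a single bundle with several members. Its members become packed clusters of level $j$. Every other block is connected in $\Lambda$, since the neighbors of a bundle are loose clusters and each of them is adjacent to all its members. Such a block becomes a cluster. It is loose if it is heavy or adjacent to a heavy bundle block, and packed otherwise.

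Of two adjacent blocks, at least one is heavy and at most one is a bundle block. This gives invariant~1. Invariant~2 holds by construction. Each new cluster has mass at most $b$ or is a cluster of level $j-1$, which gives invariant~3. There are at most $8N/b$ heavy blocks and a bundle block has fewer than $h$ neighbors, so there are $O(N/b)$ loose clusters. The construction takes time near-linear in the size of $\Lambda_{j-1}$.

\subsection{Processing a step}
We keep a \emph{clock}, initially $0$. A step of growth $g$ is processed as follows.
\begin{enumerate}
\item[(a)] Advance the clock by $g$. At every level, make each cluster containing a touched atom loose. Then replace it by the components that its atoms induce in the new $\Lambda$, all of them loose.
\item[(b)] To \emph{dissolve} a cluster of level $J$ is to make each of its atoms a loose cluster at every level. If a cluster of level $J$ was a single atom before the step and this atom was split, dissolve the resulting clusters. Then dissolve each cluster $A$ of level $J$ that has more than one atom and mass above $2b$, and advance the clock by $\omega(A)$.
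\item[(c)] For $j=1,\ldots,J$ in this order, rebuild level $j$ if the clock has reached a new multiple of $N/2^j$ during this step.
\end{enumerate}
If level $j$ is rebuilt, so are all higher levels. The epochs of $\Lambda_j$ are the periods between its rebuilds.

\begin{lemma}\label{Lem:Invariants}
The invariants are preserved, and between rebuilds the partition of $\Lambda_j$ is only refined.
\end{lemma}
\begin{proof}
In (a) and (b), clusters are only refined and no cluster becomes packed. A cluster that remains packed is the same subset of $V$ as before and has the same incident edges in $G$. So invariant~1 is preserved. Moreover, two such clusters with equal neighborhoods after the step had equal neighborhoods, of no larger size, before it. Hence bundles are only refined as well.

For invariant~2, consider a bundle of level $j-1$ after (a) or (b). We may assume that it has several members. If they were packed clusters of level $j$, they still are, because they were neither touched nor dissolved. Otherwise they lay in one cluster $A$ of level $j$, which has not been dissolved. Since $A$ was connected, each member has a neighbor in $A$. The members have the same neighbors at level $j-1$, so they lie in the same component of $A$.

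Invariant~3 is restored at level $J$ by (b). It follows at the other levels since their clusters are contained in those of level $J$.
\end{proof}

\begin{lemma}\label{Lem:Clock}
The final value of the clock is $O(N)$.
\end{lemma}
\begin{proof}
The advances in (a) sum to at most $N$. Let $\Psi$ be the sum of $(\omega(A)-b)_+$ over the clusters $A$ of level $J$ with more than one atom. Initially $\Psi=0$. Part (a) together with the first rule of (b) increases $\Psi$ by $O(g)$. Dissolving $A$ by the second rule decreases $\Psi$ by at least $\omega(A)/2$. After (c), each cluster of level $J$ has mass at most $b$ or is contained in a former cluster of level $J$, so (c) does not increase $\Psi$. Hence the advances in (b) sum to $O(N)$.
\end{proof}

It follows that level $j$ is rebuilt $O(2^j)$ times. A step creates $O(1)$ loose clusters per level for each unit by which it advances the clock. Indeed, splitting an atom into $t$ atoms adds at most $t-1$ components to its cluster, deleting an edge adds at most one, and a cluster $A$ has at most $\omega(A)$ atoms. So $\Lambda_j$ has size $O(N/b+N/2^j)=O(N/2^j)$ throughout each of its epochs.

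\subsection{Implementation}
Level $j$ works on $\Lambda_{j-1}$ and never lists the members of its bundles, except in a cluster being dissolved. Its blocks are as in the construction above: each is a cluster of level $j$, or a bundle of level $j-1$ whose members are packed at level $j$. When a bundle of the latter kind splits or releases a member, the pieces are non-adjacent, apart from an inserted edge between two touched members, which we name as an edge between blocks. Thus Lemma~\ref{Lem:Blocks} maintains the blocks under (a), going through the levels from the bottom. A second pass carries out (b), where we name all edges inside the dissolved clusters. Masses and numbers of atoms are kept as sums along the pointers.

The packed blocks with fewer than $h$ neighbors are stored in a search tree keyed by their neighborhoods. This gives the bundles of level $j$. The bundle of a block changes only if the block is new, is made loose, or is incident to an edge with a moved end. Each such event alters $O(1)$ records of $\Lambda_j$.

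We apply Lemma~\ref{Lem:Blocks} to each period between rebuilds of level $j$, including the step that ends it. Here $M$ is $O(N/2^j)$ plus a constant times the clock advance in that last step. These values of $M$ sum to $O(N)$. So level $j$ makes $\tilde O(N)$ moves in total, and its rebuilds take $\tilde O(N)$ time.

Only net changes are put in the transcript of $\Lambda_j$. A record of $\Lambda_j$ changes either because level $j$ moves, unpacks, or rebundles something, or because a record of $\Lambda$ that it represents has changed. Each record of $\Lambda$ is represented by at most one record of $\Lambda_j$. Hence the transcript length is $O(L)+\tilde O(N)$ at every level, with constants independent of $j$. Summing over the $O(\log n)$ levels, the total time is $\tilde O(N+L)$.

\subsection{The output}
The output is $\Lambda_J$ with one change: an edge incident to a trivial part gets cost $1$, and the vertex of that part as its cover. This is what allows vertices of high degree to be cut cheaply. It adds $O(N/b)$ to the transcript of each epoch, from parts that become trivial. There are $O(b)$ epochs, each with $O(N/b)$ parts.

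A non-trivial part $P$ that is a single cluster has $c(P)\leq 2b$, by invariant~3 or because it is a non-trivial atom. A bundle with several members has fewer than $h$ incident edges. Each of them leads to a trivial part or to a non-trivial single cluster, so its cost is at most $2b$. Thus $c(P)\leq 2hb$ for all non-trivial parts.

During an epoch the clock advances by less than $N/b$. With summed costs, each cost term in the growth of $\Lambda_J$ is accounted for by the growth of $\Lambda$ or by the edges inside a cluster $A$ dissolved by the second rule. The latter cost at most $\omega(A)$. So these terms sum to $O(N/b)$. With the changed costs, the only additional terms come from an edge incident to a trivial part that gets $t>1$ descendants, which contributes $t-1$. These terms also sum to $O(N/b)$, since there are always $O(N/b)$ edges and at most one disappears in each step. Hence the growth is $O(N/b)$.

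Finally, the members of a bundle are non-adjacent, so each component of $G[P]$ lies in one cluster. That cluster is an atom or has weight at most $2b/N$. This gives the bound on the grain and proves Lemma~\ref{Lem:Coarsen}.

Running the generic algorithm directly on $G$ now yields the main result.
\begin{theorem}\label{Thm:Main}
For every $h$ there is a constant $\gamma$ and a deterministic data structure for a vertex-weighted $K_h$-minor-free graph on $n$ vertices with $O(n\log^\gamma n)$ preprocessing time and $O(\log^\gamma n)$ amortized time per edge insertion or deletion. Given any $p\geq 2$, it outputs in $O(\sqrt{np}\log^\gamma n)$ time a $p$-separator $X$ of size $O(\sqrt{np}\log^\gamma n)$ such that each component of $G-X$ has $O(\sqrt{n/p}\log^\gamma n)$ neighbors, provided $p\leq n$. Within the same update time, it explicitly maintains a $p$-separator of this size for any one $p$ chosen in advance, and in particular a separator of size $O(\sqrt n\log^\gamma n)$.
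\end{theorem}
\begin{proof}
Let $\Gamma_0=G$, $N_0=n$, and $\theta_0=C$, and start a new epoch every $\lfloor n/2\rfloor$ updates. All parts are trivial and each step has growth at most $2$, so the epochs are $(N_0,\theta_0)$-compact. By~(\ref{Eq:Stages}), $s\leq\log_2\log_2n+O(1)$. For $t$ updates, $E_0N_0+L_0=O(n+t)$, so~(\ref{Eq:Time}) gives the update time.

Queries with $p\leq n/C^2$ are covered by~(\ref{Eq:Size}). For larger $p$ we output $V$. To maintain a $p$-separator explicitly, make a query every $\lceil\sqrt{np}\rceil$ updates, and in between add one endpoint of each inserted edge.
\end{proof}

\section{Separators of Optimal Size}\label{sec:Opt}
The logarithmic factors in the separator size come only from the number of stages. This number is constant if $\theta_0$ is a power of $n$. We can start from such a sketch if we spend more time per update.

\begin{lemma}\label{Lem:Start}
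There is a constant $C'$ such that for every integer $2\leq\tau\leq\sqrt n$, a sketch of grain at most $\tau^2/n$ can be maintained through $\lceil n/\tau\rceil$ updates as one $(C'n/\tau,C'\tau)$-cheap epoch. This takes $\tilde O(n)$ time initially and $\tilde O(\tau^2)$ time per update.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{Lem:Division} to $G$ with $\lambda(v)=1+nw(v)$ and $r=\tau^2$, obtaining a set $S$ of $O(n/\tau)$ vertices. Let $K_0\tau$ be the bound of that lemma on the number of neighbors. Call the components of $G-S$ \emph{regions}. Each has at most $\tau^2$ vertices and weight at most $\tau^2/n$. We ensure that a region has at most $(K_0+1)\tau$ neighbors when it is formed.

Before each update, add its endpoints to $S$. When a region $R$ has lost $\tau$ vertices to $S$ since it was formed, consider the graph on $R\setminus S$ and its $O(\tau)$ neighbors, with the edges incident to $R\setminus S$. Give load $\tau$ to the neighbors and load $1$ to the other vertices, and apply Lemma~\ref{Lem:Division} with $r=\tau^2$. Add the resulting $O(\tau)$ vertices to $S$, and replace $R$ by the components of $G[R\setminus S]$. Each of these has at most $K_0\tau$ neighbors in the set just computed and at most $\tau$ others, as required. Thus $|S|=O(n/\tau)$ throughout, and every component of $G-S$ has $O(\tau)$ neighbors.

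The parts of the sketch are the vertices of $S$ and the components of $G-S$, where components with the same neighborhood of size less than $h$ are united. Every edge is incident to a vertex of $S$ and gets cost $1$. The sketch is a minor of $G$, and it has size $O(n/\tau)$ by Lemma~\ref{Lem:Sparse}. A component that arises by splitting an old one has a neighbor inside the old one, so it is united only with other pieces of the same old component. Hence the partition is only refined. All costs are $1$, so the growth is $O(n/\tau)$. An update affects at most two regions, which we process from scratch in $\tilde O(\tau^2)$ time.
\end{proof}

\begin{theorem}\label{Thm:Opt}
Let $h$ and $0<\epsilon\leq 1$ be constants and let $p\geq 2$. There is a deterministic algorithm that, after $\tilde O(n)$ preprocessing time, explicitly maintains a $p$-separator of size $O(\sqrt{np})$ of a vertex-weighted $K_h$-minor-free graph on $n$ vertices in $O(n^\epsilon)$ amortized time per edge insertion or deletion. In particular, it maintains a separator of size $O(\sqrt n)$.
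\end{theorem}
\begin{proof}
Let $\tau=\lceil n^{\epsilon/3}\rceil$, and let $\Gamma_0$ be the result of applying Lemma~\ref{Lem:Coarsen} to the epochs of Lemma~\ref{Lem:Start}. Then $N_0=Cn/\tau^2$, $\theta_0=CC'\tau$, and the grain is at most $2\tau^2/n\leq C^2/N_0$. We have $N_0\theta_0^2=O(n)$, and~(\ref{Eq:Stages}) gives $s=O(1+\log(1/\epsilon))$. By~(\ref{Eq:Time}), $t$ updates take $\tilde O(n+t\tau^2)$ time.

As before, we recompute the $p$-separator every $\lceil\sqrt{np}\rceil$ updates and add an endpoint of each edge inserted in between. If $p\leq N_0/C^2$, we use~(\ref{Eq:Size}). Otherwise $\sqrt{np}=\Omega(n/\tau)$, so we can afford to apply Lemma~\ref{Lem:Extract} to $G$ itself with $\theta=1$, or to output $V$ if $p>n/2$.
\end{proof}

\section{Concluding Remarks}\label{sec:Concl}
Separators of nearly optimal size can be maintained in any minor-free graph with polylogarithmic update time. The main open question is whether size $O(\sqrt n)$ is possible within this time. Our approach would give it if the factors lost in the successive stages had a bounded product. This seems to require retaining some information about the cuts that pass through a contracted block.

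The update times are amortized, and we do not know how to make them worst-case. It would also be good to make the exponent $\gamma$ independent of $h$. Finally, our clusters are connected but may have large radius, so the analysis needs more than an excluded shallow minor. Can the separators of Plotkin, Rao, and Smith~\cite{PRS} be maintained in polylogarithmic time for every depth $\ell$?

\end{document}
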